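\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title[Nagata dimension one and embeddings into $L^1$]{Singularity of flows and Laakso-type spaces of Nagata dimension one that do not embed into $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
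\subjclass[2020]{30L05, 28A80, 46B85, 54F45}
\keywords{Laakso-type fractals, Nagata dimension, Lipschitz dimension, biLipschitz embeddings, flows, cuts}

\begin{document}

\begin{abstract}
We construct compact, geodesic, self-similar and Ahlfors regular metric spaces that have Nagata dimension one and admit no biLipschitz embedding into $L^1$. Hence the embedding theorem of Cheeger--Kleiner for spaces of Lipschitz dimension one does not extend to Nagata dimension one. The examples also answer a question of David on the relation between these two dimensions. They are produced by a replacement rule for squares whose horizontal and vertical flows are forced to be mutually singular.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that a doubling metric space can be one-dimensional at every scale and still fail to embed into $L^1$. The examples come from a replacement rule for squares, modelled on the replacement rule for edges behind the Laakso-type spaces of \cite{AE,AES}. They are easy to describe, so we start with them.

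\begin{example}\label{ex:main}
Fix an even integer $L\ge 6$ and divide $S:=[0,1]^2$ into $L^2$ equal squares. In the middle of $S$, take two adjacent $2\times 2$ blocks $B^-$ and $B^+$, and call their common side $\sigma$ the \emph{seam}. Replace $B^-$ by its $2$-fold cover and $B^+$ by its $3$-fold cover, each branched over the center of the block. Away from the seam, glue all sheets back to the rest of $S$ along the boundaries of the blocks. Along the seam, glue the two sheets on the left to the three sheets on the right by the rule
\[
 1\longleftrightarrow\{1\},\qquad 2\longleftrightarrow\{2,3\}.
\]
The result is a complex $K$ with $L^2+12$ squares and with the same outer boundary as $S$. Now replace every square of $K$ by a small copy of $K$, and repeat. The path metrics converge, and we denote the limit by $(X,d)$. Forgetting the sheets gives a $1$-Lipschitz map $\varphi:X\to S$.
\end{example}

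\subsection{Nagata dimension and embeddings}
Nagata dimension is the scale-invariant version of covering dimension; see \cite{LS} and Definition \ref{def:Nagata}. It is bounded above by the \emph{Lipschitz dimension} of Cheeger and Kleiner, who proved that every space of Lipschitz dimension one has a biLipschitz embedding into $L^1$ \cite{CK13}. Their theorem covers the spaces of Laakso \cite{Laakso}, and it leaves open whether Nagata dimension one is already enough. Our main result is that it is not.

\begin{theorem}\label{thm:main}
For every even $L\ge 6$, the space $(X,d)$ of Example \ref{ex:main} has the following properties.
\begin{enumerate}
\item\label{it:geom} It is compact, geodesic, self-similar and Ahlfors regular of dimension $\log(L^2+12)/\log L$.
\item\label{it:dim} It has Nagata dimension $1$ and Lipschitz dimension $2$.
\item\label{it:L1} It admits no biLipschitz embedding into any $L^1$ space.
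\end{enumerate}
\end{theorem}

There is also a version for finite graphs.

\begin{corollary}\label{cor:graphs}
There are finite connected graphs of uniformly bounded degree whose path metrics are uniformly doubling, have Nagata dimension at most one with a uniform constant, and have $L^1$-distortion tending to infinity.
\end{corollary}

We add three comments on how these statements relate to earlier work.

First, the value one is optimal. Spaces of Nagata dimension zero are biLipschitz to ultrametric spaces, and these embed into $L^1$. The known doubling spaces that do not embed include the Heisenberg group \cite{CK10a,NY}, the other non-abelian Carnot groups \cite{EGLNN}, and the folded square complexes of Lee and Sidiropoulos \cite{LSi}. All of these have Nagata dimension at least two. To our knowledge, the case of dimension one was open even without the doubling condition.

Second, in view of the theorem of Cheeger--Kleiner, David \cite{David} asked whether a compact space of Nagata dimension one can have Lipschitz dimension greater than one. Theorem \ref{thm:main} shows that it can.

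Third, graphs of bounded treewidth have Nagata dimension at most one \cite{Liu}, and they form a basic case of the conjecture of Gupta, Newman, Rabinovich and Sinclair on the $L^1$-distortion of minor-closed families \cite{GNRS}. Corollary \ref{cor:graphs} says nothing about that conjecture itself. It shows that the dimension bound alone cannot imply bounded distortion, even for doubling graphs.

\subsection{Proof of Theorem \ref{thm:main} (Outline)}
The space has to satisfy two competing requirements. To rule out an embedding, we want straight lines in all directions through every point. To have dimension one, these lines must never assemble into a surface.

The first requirement holds because every segment in $S$ lifts to $X$ through every point above it. For the second, the mechanism resembles the one behind the singularity of Sobolev spaces discovered by Anttila, Eriksson-Bique and Shimizu \cite{AES}. There, a function lying in two Sobolev spaces produces a measure that has to follow two different systems of Bernoulli weights, and so it vanishes. Here there are two directions in place of two exponents. A surface spanning the boundary of $K$ would carry a horizontal flow and a vertical flow with the \emph{same} weights. The left block would then force the weights $(\frac12,\frac12)$ on the two copies of the seam, and the right block would force $(\frac13,\frac23)$. So no such surface exists. By the duality of flows and potentials, there is instead a circle-valued potential on $K$ that winds once around the boundary. It retracts every cell of $X$ onto the boundary of that cell, and this gives Nagata dimension one.

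The same singularity is the main difficulty in proving non-embeddability. Lines in different directions are carried by mutually singular measures, so we cannot differentiate an embedding in all directions at one typical point. Instead we zoom in one direction at a time, near a line on which the embedding is maximally stretched. We show that this straightens \emph{all} lines in that direction, a property that survives further zooming. Once sufficiently many directions are straight, a counting argument shows that cuts cannot keep the sheets of $X$ apart.

\subsection{Other sources of the method}
Removing two-dimensional homology by inserting branched covers goes back to Pontryagin \cite{Pontryagin}, and open maps that raise dimension go back to Kolmogorov \cite{Kolmogorov}. Mutually singular flow measures on one Laakso-type space appear in the work of Schioppa \cite{Schioppa}. The study of maps into $L^1$ through cuts that are monotone along geodesics is due to Cheeger--Kleiner \cite{CK10b} and Lee--Raghavendra \cite{LR}. The idea that such cuts cannot separate two sheets with a common boundary is from Lee--Sidiropoulos \cite{LSi}. Their sheets are Euclidean squares, whereas $X$ contains no disc, so we argue only on the boundary. Working near a maximal directional derivative is a classical device, used for instance by Preiss \cite{Preiss}.

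\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the definitions. In Section \ref{sec:construction} we construct $X$ and establish its basic geometry. Section \ref{sec:flows} treats flows and the upper bounds for the two dimensions. The differentiation theorem is in Section \ref{sec:diff}. In Section \ref{sec:nonembed} we prove Theorem \ref{thm:main} and Corollary \ref{cor:graphs}, and list some open problems.

\section{Preliminary}\label{sec:prelim}

\subsection{Metric spaces and dimensions}
A compact metric space is \emph{Ahlfors regular of dimension $Q$} if it carries a Borel measure $\mu$ such that $\mu(B(x,r))$ is comparable to $r^Q$, uniformly in $x$ and $0<r\le1$.

\begin{definition}\label{def:Nagata}
A metric space has \emph{Nagata dimension} at most $k$ with constant $C$ if for every $s>0$ it has a cover by sets of diameter at most $Cs$, such that every set of diameter at most $s$ meets at most $k+1$ members of the cover.
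\end{definition}

This property passes to subsets with the same constant. A connected space with more than one point has Nagata dimension at least one.

\begin{definition}
A Lipschitz map $f:Z\to\R^k$ is \emph{Lipschitz light} if there is $C$ with the following property. If $r>0$, if $W\subseteq\R^k$ has diameter at most $r$, and if $x_0,\dots,x_m\in f^{-1}(W)$ satisfy $d(x_{i-1},x_i)\le r$ for all $i$, then $d(x_0,x_m)\le Cr$. The \emph{Lipschitz dimension} of $Z$ is the least $k$ for which such a map exists.
\end{definition}

The following result is needed only for the lower bound on Lipschitz dimension.

\begin{theorem}[Cheeger--Kleiner \cite{CK13}]\label{thm:CK}
A metric space of Lipschitz dimension at most one has a biLipschitz embedding into an $L^1$ space.
\end{theorem}

\subsection{Cuts}
Let $Y$ be a finite set. A subset $E\subseteq Y$ is called a \emph{cut}, and we put $d_E(x,y):=|1_E(x)-1_E(y)|$. The cut \emph{separates} $x$ and $y$ if $d_E(x,y)=1$. A metric $\rho$ on a set $Z$ is of \emph{$L^1$-type} if on every finite $Y\subseteq Z$ it can be written as
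\begin{equation}\label{eq:cuts}
 \rho=\sum_{E\subseteq Y}\lambda_E\,d_E,\qquad \lambda_E\ge0 .
\end{equation}
The metric of any $L^1$ space is of $L^1$-type, because $|a-b|=\int_\R|1_{\{a>t\}}-1_{\{b>t\}}|\,dt$; see \cite{DL}. For fixed $Y$, the functions \eqref{eq:cuts} form a finitely generated cone, which is closed. So being of $L^1$-type is preserved under pointwise limits.

\begin{lemma}\label{lem:between}
Suppose that \eqref{eq:cuts} holds and that $\rho(x,z)=\rho(x,y)+\rho(y,z)$ for some $x,y,z\in Y$. Then no cut with $\lambda_E>0$ separates $y$ from both $x$ and $z$.
\end{lemma}

\begin{proof}
Every cut satisfies $d_E(x,z)\le d_E(x,y)+d_E(y,z)$, and the inequality is strict for a cut that separates $y$ from both $x$ and $z$.
\end{proof}

\section{Construction of the fractal}\label{sec:construction}

Throughout, $L\ge6$ is even and $N:=L^2+12$. The \emph{level-$n$ grid} is the subdivision of $S$ into squares of side $L^{-n}$. A \emph{chord} of a closed square is its intersection with a line that meets it. If $f:Z\to S$ is a map and $I\subseteq S$ is a segment, a \emph{lift} of $I$ is a continuous map $\gamma:I\to Z$ with $f\circ\gamma=\id_I$.

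\subsection{The generator}
Put
\[
 B^-:=[\tfrac12-\tfrac2L,\tfrac12]\times[\tfrac12-\tfrac1L,\tfrac12+\tfrac1L],
 \qquad
 B^+:=[\tfrac12,\tfrac12+\tfrac2L]\times[\tfrac12-\tfrac1L,\tfrac12+\tfrac1L].
\]
These blocks are disjoint from $\partial S$. Let $A$ be the closure of $S\setminus(B^-\cup B^+)$. Orient the seam $\sigma:=B^-\cap B^+$ upwards, and let $P^\pm:=A\cap B^\pm$, oriented counterclockwise around $B^\pm$. Thus $\partial B^-$ is the loop $\sigma P^-$ and $\partial B^+$ is the loop $P^+\sigma^{-1}$.

Let $\Omega^-$ be the $2$-fold cover of $B^-$ and $\Omega^+$ the $3$-fold cover of $B^+$, branched over the centers. They are closed discs, made of $8$ and $12$ squares arranged cyclically around the branch point. Attach to $A$ two copies $\sigma_1,\sigma_2$ of $\sigma$ by their endpoints. Then attach $\Omega^-$ and $\Omega^+$ along the loops
\begin{equation}\label{eq:loops}
 \sigma_1P^-\,\sigma_2P^-
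 \qquad\text{and}\qquad
 P^+\sigma_1^{-1}\,P^+\sigma_2^{-1}\,P^+\sigma_2^{-1},
\end{equation}
identifying only points that lie above the same point of $S$. The resulting complex $K$ is the \emph{generator}. It has $N$ squares, and the projection $\varphi_1:K\to S$ maps each of them isometrically onto a level-$1$ grid square. There is exactly one point of $K$ above each point of $\partial S$, so we regard $\partial S$ as a subset of $K$.

\begin{lemma}\label{lem:liftK}
If $x\in K$ and $I\subseteq S$ is a segment containing $\varphi_1(x)$, then $I$ has a lift through $x$.
\end{lemma}

\begin{proof}
We claim that for every $x\in K$ and every grid square $R$ containing $\varphi_1(x)$, some square of $K$ above $R$ contains $x$. If $R\subseteq A$, then $x$ is the only point above $\varphi_1(x)$ and the claim is clear. If $R\subseteq B^\pm$, then $x$ lies in the image of $\Omega^\pm$, because both loops in \eqref{eq:loops} traverse both $\sigma_1$ and $\sigma_2$. The claim then follows from the same property of the branched cover $\Omega^\pm\to B^\pm$. Now split $I$ into finitely many segments, each inside a grid square, and lift them one after another, starting from $x$.
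\end{proof}

\subsection{Replacement rule}
Let $K_0:=S$. Suppose that $K_n$ is a square complex with a map $\varphi_n:K_n\to S$ that sends each square isometrically onto a level-$n$ grid square. We obtain $K_{n+1}$ by replacing each square with a copy of $K$, scaled by $L^{-n}$ and glued along its boundary $\partial S$. Here $\varphi_n$ is used to identify the square with a scaled copy of $S$. Applying $\varphi_1$ in each copy defines $\pi_{n+1}:K_{n+1}\to K_n$, and we put $\varphi_{n+1}:=\varphi_n\circ\pi_{n+1}$.

We write $W_n$ for the set of squares of $K_n$ and identify it with the set of words $W_1^n$. We write $G_n$ for the $1$-skeleton of $K_n$. Each point of $G_n$ has exactly one preimage in $K_{n+1}$, so $G_n\subseteq G_{n+1}$. A path in $K_n$ is \emph{polygonal} if it consists of finitely many segments, each inside a square. The infimum of the lengths of such paths defines a geodesic metric $d_n$, for which $\pi_n$ and $\varphi_n$ are $1$-Lipschitz.

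\begin{lemma}\label{lem:Kn}
The following hold for all $n\ge0$.
\begin{enumerate}
\item\label{it:lift} A polygonal path in $K_n$ lifts to a polygonal path of the same length in $K_{n+1}$, through any given preimage of any of its points.
\item\label{it:dn} $d_{n+1}(x,y)\le d_n(\pi_{n+1}(x),\pi_{n+1}(y))+L^{-n}$ for all $x,y\in K_{n+1}$.
\item\label{it:deg} Every edge of $K_n$ lies in at most $4$ squares, and every vertex lies in at most $12$.
\item\label{it:star} If $Z\subseteq K_n$ is connected and $\diam\varphi_n(Z)<L^{-n}$, then the squares meeting $Z$ have a common vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:lift}: Every preimage of a point of a square $w$ lies in the copy of $K$ that replaces $w$. Apply Lemma \ref{lem:liftK} to each segment in turn.

\eqref{it:dn}: By \eqref{it:lift}, it suffices to consider $x,y$ with the same image $z$. Join $z$ to $G_n$ by a segment of length at most $L^{-n}/2$. Its lifts through $x$ and through $y$ end at the same point.

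\eqref{it:deg}: The bounds hold in $K$ by inspection. Since the blocks are disjoint from $\partial S$, a replacement does not change the number of squares at an old vertex or along an old edge. A new vertex on an old edge lies in at most $8$ squares. All other new vertices and edges are interior to one copy of $K$.

\eqref{it:star}: The set $\varphi_n(Z)$ lies in the open square $O$ of side $2L^{-n}$ centered at some grid vertex $z$. The set $\varphi_n^{-1}(O)$ is the union of those open faces of $K_n$ that have a vertex above $z$, and each of them has exactly one such vertex. Hence $\varphi_n^{-1}(O)$ is the disjoint union of the open stars of the vertices above $z$. The connected set $Z$ lies in one of these stars, and every square meeting that star contains its center.
\end{proof}

\subsection{Limit space}
Let $X$ be the inverse limit of the complexes $K_n$, with projections $\Pi_n:X\to K_n$, and put $\varphi:=\Pi_0$. By Lemma \ref{lem:Kn}-\eqref{it:dn}, the increasing limit $d(x,y):=\lim_n d_n(\Pi_nx,\Pi_ny)$ satisfies
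\begin{equation}\label{eq:metric}
 d_n(\Pi_nx,\Pi_ny)\le d(x,y)\le d_n(\Pi_nx,\Pi_ny)+2L^{-n}.
\end{equation}
So $d$ is a metric inducing the inverse limit topology, and $\diam X\le4$. Points of $G_n$ have unique preimages, so we regard $G_n$ as a subset of $X$. In particular, $\partial S=G_0=\varphi^{-1}(\partial S)$.

For $w\in W_n$, the \emph{cell} $X_w:=\Pi_n^{-1}(w)$ is a copy of $X$. Let $F_w:X\to X_w$ be the natural bijection. It maps $\partial S$ onto $\partial w$. It satisfies $\varphi\circ F_w=f_w\circ\varphi$, where $f_w$ is the homothety with ratio $L^{-n}$ from $S$ onto $\varphi_n(w)$. Moreover, $F_w\circ F_{w'}=F_{ww'}$.

\begin{proposition}\label{prop:geom}
The space $(X,d)$ has the following properties.
\begin{enumerate}
\item\label{it:lines} Every segment $I\subseteq S$ has a lift through every point of $\varphi^{-1}(I)$, and every lift is an isometric embedding. Each lift extends to a lift of the chord of $S$ containing $I$. All lifts of a chord of $S$ have the same endpoints.
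\item\label{it:sim} For $w\in W_n$, the map $F_w$ is a similarity with ratio $L^{-n}$.
\item\label{it:AR} $X$ is compact, geodesic and Ahlfors regular of dimension $\log N/\log L$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{it:lines}: Existence follows by iterating Lemma \ref{lem:Kn}-\eqref{it:lift}. A lift of $I$ to $K_n$ is polygonal, because the preimage of an open grid face is a disjoint union of open faces. As $\varphi_n$ is $1$-Lipschitz, such a lift is isometric. Letting $n\to\infty$, lifts to $X$ are isometric. We extend a lift by lifting the remaining segments from its endpoints. The endpoints of a chord lie on $\partial S$, where $\varphi$ is one-to-one.

\eqref{it:sim}: For $m\ge n$, the part of $K_m$ above $w$ is a scaled copy of $K_{m-n}$, attached to the rest only along $\partial w$. Consider an excursion of a polygonal path out of this part, from $x\in\partial w$ to $y\in\partial w$. Inside the part, lift the segment from $\varphi_m(x)$ to $\varphi_m(y)$. This lift joins $x$ to $y$ and is no longer than the excursion. So distances in the part are the scaled distances of $K_{m-n}$. Let $m\to\infty$.

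\eqref{it:AR}: The inverse limit is compact, and by \eqref{eq:metric} it has approximate midpoints. Hence it is geodesic. Let $\mu$ be the image of the uniform Bernoulli measure on $W_1^{\N}$ under the coding map, which sends $w_1w_2\dots$ to the point of $\bigcap_nX_{w_1\dots w_n}$.

Let $L^{-n-1}<r\le L^{-n}$ and $x\in X_w$ with $w\in W_n$. The ball $B(x,r)$ contains a cell of level $n+2$, so its measure is at least $N^{-n-2}$. Apply Lemma \ref{lem:Kn}-\eqref{it:star} to the projections of geodesics starting at $x$. It shows that every level-$n$ cell meeting $B(x,r)$ shares a vertex with $X_w$. There are at most $48$ such cells, so $\mu(B(x,r))\le48N^{-n}$.
\end{proof}

\section{Flows and dimension}\label{sec:flows}

\subsection{Singularity of flows}
Let $J:W_1\to\R$, and let $e$ be an edge of $K$ not contained in $\partial S$. The squares containing $e$ project to one side or the other of $\varphi_1(e)$. We say that $J$ is \emph{balanced} at $e$ if its sums over these two groups of squares agree.

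\begin{definition}
The function $J$ is a \emph{horizontal flow} if it is balanced at all such vertical edges, and a \emph{vertical flow} if it is balanced at all such horizontal edges. It is a \emph{unit} flow if $J\ge0$ and the values of $J$ above each grid square add up to $1$. For a unit flow, $m_J$ denotes the image in $X$ of the Bernoulli measure with weights $L^{-2}J(w)$.
\end{definition}

Positive unit flows exist in both directions. For a vertical flow, take the value $1$ on $A$, the value $\frac12$ on $\Omega^-$ and the value $\frac13$ on $\Omega^+$. For a horizontal flow, keep the values on $A$ and $\Omega^+$. In $\Omega^-$, take $\frac13$ on the rows that end on $\sigma_1$ and $\frac23$ on the rows that end on $\sigma_2$.

\begin{proposition}\label{prop:singular}
A function that is both a horizontal and a vertical flow vanishes. If $J$ is a horizontal unit flow and $J'$ is a vertical unit flow, then $m_J$ and $m_{J'}$ are mutually singular.
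\end{proposition}

\begin{proof}
Suppose that $J$ is balanced at all edges not contained in $\partial S$. Going around the branch points, we see that $J$ has a constant value $\alpha$ on $\Omega^-$ and a constant value $\beta$ on $\Omega^+$. Balance along $\sigma_1$ and $\sigma_2$ gives
\begin{equation}\label{eq:flowsystem}
 \alpha-\beta=0,\qquad \alpha-2\beta=0 .
\end{equation}
So $\alpha=\beta=0$, and balance at the remaining edges gives $J=0$ on $A$.

In particular, unit flows $J,J'$ as in the statement are different. By the law of large numbers, their Bernoulli measures are mutually singular. Both $m_J$ and $m_{J'}$ project to Lebesgue measure on $S$, so they do not charge $\bigcup_nG_n$. Every point outside this set has a unique coding, and the claim follows.
\end{proof}

\subsection{Retractions}
We use Proposition \ref{prop:singular} in its dual form. The system \eqref{eq:flowsystem} has only the trivial solution, so its transpose can be solved with any right-hand side. This produces a potential.

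\begin{proposition}\label{prop:retract}
There is a Lipschitz map $\psi:K\to\partial S$ that is the identity on $\partial S$.
\end{proposition}

\begin{proof}
We construct a Lipschitz map $U:K\to\R/\Z$. On $A$, let $U$ be the polar angle around the center of $S$, divided by $2\pi$. Then $U|_{\partial S}$ is a biLipschitz homeomorphism onto $\R/\Z$, and $U$ increases by $\frac12$ along each of $P^-$ and $P^+$.

Let $U$ change linearly along $\sigma_i$, with total increment $t_i$. This agrees with the values at the endpoints provided that $t_i\in\frac12+\Z$. The total increments along the two loops \eqref{eq:loops} are
\[
 1+t_1+t_2\qquad\text{and}\qquad \tfrac32-t_1-2t_2 .
\]
Both vanish for $t_1=-\frac72$ and $t_2=\frac52$, and these numbers lie in $\frac12+\Z$. With this choice, the function induced by $U$ on the circle $\partial\Omega^\pm$ lifts to a real-valued Lipschitz function. Extend it to a Lipschitz function on the disc $\Omega^\pm$ and reduce modulo $\Z$. This defines $U$ on all of $K$. Put $\psi:=(U|_{\partial S})^{-1}\circ U$.
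\end{proof}

Let $\Lambda\ge1$ be a Lipschitz constant of $\psi$, where $\partial S$ has its path metric. Let $d_{G_n}$ be the path metric of $G_n$, whose edges have length $L^{-n}$. Apply the scaled map $\psi$ in every copy of $K$ inside $K_{n+1}$. These maps are the identity on $G_n$, so they fit together. The resulting map multiplies the lengths of polygonal paths by at most $\Lambda$. Composing it with $\Pi_{n+1}$, we obtain a $\Lambda$-Lipschitz map
\[
 \psi_n:(X,d)\to(G_n,d_{G_n}),\qquad \psi_n|_{G_n}=\id,\qquad \psi_n(X_w)\subseteq\partial w\ \text{ for } w\in W_n .
\]
In particular,
\begin{equation}\label{eq:skeleton}
 d\le d_{G_n}\le\Lambda d\quad\text{on }G_n .
\end{equation}

\begin{theorem}\label{thm:dimensions}
The space $X$ has Nagata dimension one, and $\varphi:X\to\R^2$ is Lipschitz light.
\end{theorem}

\begin{proof}
Since $X$ is connected, we only need the upper bound for the Nagata dimension. If $s\ge1/(4\Lambda)$, we use the cover $\{X\}$. Otherwise, let $n\ge0$ be the largest integer with $\Lambda s<L^{-n}/4$. For a vertex $b$ of $G_n$, let $H_b\subseteq G_n$ be the closed $d_{G_n}$-ball of radius $L^{-n}/2$ around $b$. The sets $\psi_n^{-1}(H_b)$ cover $X$. Since $\psi_n$ moves points by at most $4L^{-n}$, they have diameter at most $9L^{-n}\le36L\Lambda s$.

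Let $Z\subseteq X$ have diameter at most $s$. Then $\psi_n(Z)$ has diameter less than $L^{-n}/4$. If it contains a point at distance less than $L^{-n}/4$ from a vertex $b$, then $H_b$ is the only one of these balls that it meets. If not, then it lies in the interior of a single edge, and it meets at most two of the balls. This proves the first claim.

Next, let $W\subseteq\R^2$ have diameter at most $r$, and let $x_0,\dots,x_m\in\varphi^{-1}(W)$ satisfy $d(x_{i-1},x_i)\le r$. If $r\ge\frac12$, then $d(x_0,x_m)\le8r$. Otherwise, let $n\ge0$ be the largest integer with $2r<L^{-n}$. Join consecutive points by geodesics. The resulting path has $\varphi$-image of diameter at most $2r$. By Lemma \ref{lem:Kn}-\eqref{it:star}, the level-$n$ cells containing $x_0$ and $x_m$ intersect. Hence $d(x_0,x_m)\le8L^{-n}\le16Lr$.
\end{proof}

\section{Differentiation along lines}\label{sec:diff}

Fix $D\ge1$, and let $\cD$ be the set of metrics $\rho$ on $X$ that are of $L^1$-type and satisfy
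\[
 d\le\rho\le Dd .
\]
By the Arzel\`a--Ascoli theorem, $\cD$ is compact in the uniform topology. For $w\in W_n$, the \emph{zoom}
\[
 Z_w\rho(x,y):=L^n\rho(F_w(x),F_w(y))
\]
maps $\cD$ into itself, by Proposition \ref{prop:geom}-\eqref{it:sim}. We call $\cA\subseteq\cD$ \emph{invariant} if it is non-empty, closed, and mapped into itself by all zooms.

\begin{definition}
Let $v\in\R^2$ be a unit vector. A \emph{$v$-line} is a lift to $X$ of a non-degenerate segment parallel to $v$. A metric $\rho\in\cD$ is \emph{$v$-straight with speed $\kappa$} if $\rho(\gamma(z),\gamma(z'))=\kappa|z-z'|$ for every $v$-line $\gamma:I\to X$ and all $z,z'\in I$.
\end{definition}

\begin{theorem}\label{thm:straight}
Suppose that $\cD\neq\emptyset$, and let $\cV$ be a finite set of unit vectors. Then some $\rho\in\cD$ is $v$-straight for every $v\in\cV$, with a speed that may depend on $v$.
\end{theorem}

The proof is at the end of the section. Until then, we fix a unit vector $v$ and an invariant set $\cA$.

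\subsection{Deficits}
Let $\kappa\in[1,D]$ be the supremum of
\[
 \frac{\rho(\gamma(z),\gamma(z'))}{|z-z'|}
\]
over all $\rho\in\cA$ and all $v$-lines $\gamma:[z,z']\to X$. The \emph{deficit} of such a line is
\[
 \delta_\rho(\gamma):=\kappa|z-z'|-\rho(\gamma(z),\gamma(z'))\ge0 .
\]
Let $\gamma_1,\dots,\gamma_k$ be restrictions of $\gamma$ to segments with disjoint interiors. The remaining pieces of $\gamma$ have non-negative deficit, so the triangle inequality gives
\begin{equation}\label{eq:super}
 \sum_{i=1}^k\delta_\rho(\gamma_i)\le\delta_\rho(\gamma).
\end{equation}

Let $v^\perp$ be a unit normal to $v$, and put $\ell_t:=\{z\in\R^2:\langle z,v^\perp\rangle=t\}$. The chord $c_t:=\ell_t\cap S$ is non-empty for $t$ in a compact interval $T$. All lifts of $c_t$ have the same endpoints. So they have the same deficit, which we denote by $\delta_\rho(t)$; it is zero if $c_t$ is a point.

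The endpoints of $c_t$ are continuous piecewise affine functions of $t$. By Proposition \ref{prop:geom}-\eqref{it:lines}, the metric $d$ is the Euclidean distance on $\partial S$. Hence there is $C_0=C_0(v,D)$ such that
\begin{equation}\label{eq:Lip}
 |\delta_\rho(t)-\delta_\rho(t')|\le C_0|t-t'|\qquad\text{for all }\rho\in\cA\text{ and }t,t'\in T .
\end{equation}
Define
\[
 \Theta(\rho):=\int_T\delta_\rho(t)\,dt .
\]
This is a continuous function on $\cA$. If $\Theta(\rho)=0$, then every lift of every $c_t$ has deficit zero. Every $v$-line extends to such a lift, so by \eqref{eq:super} the metric $\rho$ is then $v$-straight with speed $\kappa$.

We also record how deficits scale. Let $w\in W_n$, and suppose that $\ell_t$ meets the square $\varphi_n(w)$. Write $f_w^{-1}(\ell_t)=\ell_{t'}$. Then every lift of the chord $\ell_t\cap\varphi_n(w)$ inside $X_w$ has $\rho$-deficit
\[
 \delta_\rho(w,t):=L^{-n}\delta_{Z_w\rho}(t').
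\]
We put $\delta_\rho(w,t):=0$ if $\ell_t$ misses $\varphi_n(w)$. A change of variables gives
\begin{equation}\label{eq:scale}
 \int_\R\delta_\rho(w,t)\,dt=L^{-2n}\,\Theta(Z_w\rho).
\end{equation}

\subsection{From one line to all lines}
We first find a single long chord with no deficit.

\begin{lemma}\label{lem:extremal}
There are $\rho\in\cA$ and $t_0\in T$ such that $c_{t_0}$ has length at least $\frac12$ and $\delta_\rho(t_0)=0$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. Choose $\rho\in\cA$ and a $v$-line $\gamma:I\to X$ with $\delta_\rho(\gamma)\le\varepsilon|I|$, where $|I|$ is the length of $I$. We assume $|v_1|\ge|v_2|$; in the other case, exchange the words vertical and horizontal.

For large $n$, the vertical lines of the level-$n$ grid cut out of $I$ at least $|I|L^n/2$ segments that join two consecutive vertical lines. Each of them has length at least $L^{-n}$, and its interior crosses at most one horizontal grid line. So each contains a chord of a grid square that has length at least $L^{-n}/2$. By \eqref{eq:super}, the restriction of $\gamma$ to one of these chords has deficit at most $2\varepsilon L^{-n}$.

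The interior of this chord lies in one open grid face. Hence the restriction lies in a single cell $X_w$ with $w\in W_n$. Thus $Z_w\rho\in\cA$ has deficit at most $2\varepsilon$ on a chord of $S$ of length at least $\frac12$. Let $\varepsilon\to0$, and use the compactness of $\cA\times T$ and \eqref{eq:Lip}.
\end{proof}

The next lemma is the main step. Chords at distance $h$ from the extremal chord have deficit of order at most $h$. We distribute this deficit among many cells of size comparable to $h$.

\begin{lemma}\label{lem:spread}
There is $\rho\in\cA$ with $\Theta(\rho)=0$.
\end{lemma}

\begin{proof}
By compactness, it is enough to show that $\inf_{\cA}\Theta=0$. Let $\rho$ and $t_0$ be as in Lemma \ref{lem:extremal}. Replacing $v^\perp$ by $-v^\perp$ if necessary, we may assume that $t_0$ is not the right endpoint of $T$.

Fix $m\in\N$. Choose $n>m$ so large that, with $h:=4L^{-n}$, the following holds for all $t\in T_h:=(t_0,t_0+h)$: the chord $c_t$ has length at least $\frac14$ and contains no vertex of the level-$m$ grid. Then all these chords cross the same level-$m$ grid squares $R_1,\dots,R_k$, in the same order and through the same open edges. Comparing lengths gives $k\ge L^m/6$.

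Lift the middle chord $c_{t_0+h/2}$ to $K_m$, and let $w_1,\dots,w_k\in W_m$ be the squares that the lift visits. Then $w_i$ lies above $R_i$, and $w_i$ and $w_{i+1}$ share an edge above $R_i\cap R_{i+1}$. For each $i$, choose a point of the middle chord in the interior of $R_i$, and a level-$n$ grid square $R_i'$ containing that point. The grids are nested, so $R_i'\subseteq R_i$. Since $\diam R_i'<h/2$, the line $\ell_t$ can meet $R_i'$ only when $t\in T_h$. Choose $w_i'\in W_n$ above $R_i'$ with $X_{w_i'}\subseteq X_{w_i}$.

Fix $t\in T_h$. For each $i$ we choose a lift of $c_t\cap R_i$ inside $X_{w_i}$. If $\ell_t$ meets $R_i'$, we first lift $\ell_t\cap R_i'$ inside $X_{w_i'}$ and then extend, using Proposition \ref{prop:geom}-\eqref{it:lines} in the copy $X_{w_i}$ of $X$. Otherwise, we take any lift. In both cases the endpoints are the unique points of $\partial w_i$ above the endpoints of $c_t\cap R_i$. So consecutive lifts meet on the common edge of $w_i$ and $w_{i+1}$, and together they form a lift of $c_t$. By \eqref{eq:super} and \eqref{eq:Lip},
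\[
 \sum_{i=1}^k\delta_\rho(w_i',t)\le\delta_\rho(t)\le C_0h .
\]
Integrating over $T_h$ and using \eqref{eq:scale}, we obtain
\[
 L^{-2n}\sum_{i=1}^k\Theta(Z_{w_i'}\rho)\le C_0h^2=16C_0L^{-2n}.
\]
Therefore $\inf_{\cA}\Theta\le16C_0/k\le96C_0L^{-m}$. The constant $C_0$ does not depend on $m$, so we may let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:straight}]
Given an invariant set $\cA$ and a unit vector $v$, let $\cA_v$ consist of the metrics in $\cA$ that are $v$-straight with the speed $\kappa$ defined above. This set is closed, and it is non-empty by Lemma \ref{lem:spread}. Each $F_w$ maps $v$-lines to $v$-lines, so $\cA_v$ is preserved by zooms. Thus $\cA_v\subseteq\cA$ is again invariant. Start from $\cA=\cD$, and apply this operation once for each $v\in\cV$.
\end{proof}

\section{Non-embeddability}\label{sec:nonembed}

\subsection{Counting cuts}
We now show that straightness in many directions is incompatible with the lower bound $\rho\ge d$.

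\begin{theorem}\label{thm:empty}
For every $D\ge1$, the set $\cD$ is empty.
\end{theorem}

\begin{proof}
Suppose that $\cD\ne\emptyset$, and fix an integer $M>48LD$.

We first choose a finite configuration. Let $R\subseteq B^-$ be a level-$1$ grid square, and let $w,w'$ be the two squares of $K$ above it. Choose $z_1,\dots,z_M\in R$ at distance at least $1/(4L)$ from $\partial R$, with no three on a line. Choose $x_j\in X_w$ and $y_j\in X_{w'}$ above $z_j$. A path in $K$ from $\Pi_1x_j$ to $\Pi_1y_j$ has to leave $w$ and enter $w'$. Hence
\begin{equation}\label{eq:sheets}
 d(x_j,y_j)\ge\frac1{2L}\qquad\text{for all }j .
\end{equation}

Fix $\eta\in(0,1)$ such that no line passes within distance $\eta$ of three of the points $z_j$. Let $\cV$ be a finite set of unit vectors that contains the two coordinate vectors and has the following property. For each $j$, the endpoints of the chords through $z_j$ with directions in $\cV$ divide $\partial S$ into arcs of length at most $\eta$. Let $Y_0\subseteq\partial S$ consist of all these endpoints and the four corners of $S$. We call the open arcs between consecutive points of $Y_0$ \emph{gaps}.

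Let $\rho\in\cD$ be given by Theorem \ref{thm:straight} for the set $\cV$. Write $\rho=\sum_E\lambda_Ed_E$ on the finite set
\[
 Y:=Y_0\cup\{x_1,y_1,\dots,x_M,y_M\}.
\]
From now on we only consider cuts with $\lambda_E>0$. A gap is \emph{active} for $E$ if $E$ separates its two endpoints. The sides of $S$ are lines in the coordinate directions, and $\rho$ is straight along them. By Lemma \ref{lem:between}, each side contains at most one active gap. So $E$ has at most four active gaps. Mark one point in each of them.

We claim that if $E$ separates $x_j$ and $y_j$, then $z_j$ is within distance $\eta$ of a segment joining two distinct marked points. List the endpoints of the chosen chords through $z_j$ in cyclic order as $s_1,\dots,s_{2k}$, with indices modulo $2k$. Then $s_i$ and $s_{i+k}$ are the endpoints of one chord. This chord has a lift through $x_j$ and a lift through $y_j$, and both lifts join $s_i$ to $s_{i+k}$. By straightness,
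\[
 \rho(s_i,x_j)+\rho(x_j,s_{i+k})=\rho(s_i,s_{i+k})=\rho(s_i,y_j)+\rho(y_j,s_{i+k}).
\]
If $E$ did not separate $s_i$ and $s_{i+k}$, it would separate one of $x_j,y_j$ from both of them, contrary to Lemma \ref{lem:between}. So $E$ separates $s_i$ and $s_{i+k}$ for every $i$.

In particular, $E$ separates $s_i$ and $s_{i+1}$ for some $i$. It then also separates $s_{i+k}$ and $s_{i+k+1}$. So each of these two arcs contains an active gap, and hence a marked point. One of these marked points is within $\eta$ of $s_i$, and the other is within $\eta$ of $s_{i+k}$. Since $z_j$ is a convex combination of $s_i$ and $s_{i+k}$, the claim follows.

There are at most six segments joining marked points, and each passes within $\eta$ of at most two of the points $z_j$. Hence $E$ separates at most $12$ of the pairs $\{x_j,y_j\}$. If it separates any of them, it has at least two active gaps. Writing $a(E)$ for the number of active gaps, we conclude that
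\[
 \sum_{j=1}^Md_E(x_j,y_j)\le6\,a(E).
\]
The sum $\sum_E\lambda_E\,a(E)$ equals the sum of the $\rho$-distances between consecutive points of $Y_0$. This is at most $4D$, because $\partial S$ has length $4$. Together with \eqref{eq:sheets}, we get
\[
 \frac M{2L}\le\sum_{j=1}^M\rho(x_j,y_j)\le6\sum_E\lambda_E\,a(E)\le24D .
\]
This contradicts the choice of $M$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part \eqref{it:geom} is Proposition \ref{prop:geom}. If $f$ were a biLipschitz embedding of $X$ into an $L^1$ space, then a multiple of $\|f(x)-f(y)\|_1$ would belong to $\cD$ for some $D$. So \eqref{it:L1} follows from Theorem \ref{thm:empty}. By Theorem \ref{thm:dimensions}, the Nagata dimension is $1$ and the Lipschitz dimension is at most $2$. By \eqref{it:L1} and Theorem \ref{thm:CK}, the Lipschitz dimension is greater than $1$. This proves \eqref{it:dim}.
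\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
We take the graphs $G_n$, with parallel edges merged, and write $V_n$ for their vertex sets. The degrees are bounded by Lemma \ref{lem:Kn}-\eqref{it:deg}. By \eqref{eq:skeleton}, the rescaled path metric on $V_n$ is $\Lambda$-biLipschitz to $d$. So the doubling property and the bound on Nagata dimension are inherited from $X$, with uniform constants.

Suppose that the distortions stay bounded along a subsequence. Then there are $D\ge1$ and metrics $\rho_n$ of $L^1$-type on $V_n$ with $d\le\rho_n\le Dd$, for infinitely many $n$. The sets $V_n$ increase, and their union is dense in $X$. A diagonal subsequence of $\rho_n$ converges pointwise on this union. The limit extends by continuity to an element of $\cD$, which contradicts Theorem \ref{thm:empty}.
\end{proof}

\subsection{Open problems}
Our argument uses compactness, and it gives no rate of growth in Corollary \ref{cor:graphs}. We close with three other questions that it leaves open.

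The dimension of our examples tends to $2$ as $L\to\infty$. The method cannot go below $2$, because it needs $\varphi(X)$ to contain a square.

\begin{question}
Does every Ahlfors regular space of dimension less than $2$ have a biLipschitz embedding into $L^1$?
\end{question}

The singularity of the horizontal and vertical flows is essential to the construction. It would be interesting to know what happens when a single measure controls all the analysis.

\begin{question}
Does every complete doubling metric measure space that supports a Poincar\'e inequality and has Nagata dimension one admit a biLipschitz embedding into $L^1$?
\end{question}

Finally, the two dimensions differ only by one in Theorem \ref{thm:main}.

\begin{question}
Is there a doubling space of Nagata dimension one and infinite Lipschitz dimension?
\end{question}

\end{document}
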